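\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sol}{\mathcal S}

\title{Borel divisions of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every composite number $r$ the sphere $\Sph^2$ can be
partitioned into $r$ Borel sets which are congruent under rotations. In
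particular, four pieces are possible. For these $r$ this answers
Mycielski's question whether the sphere can be divided into congruent
pieces without the axiom of choice. The main step is the construction of
a Borel perfect matching in certain regular forests generated by
algebraic rotations, with no null set discarded. We build polygonal
matchings which miss sparser and sparser sets of vertices. Consecutive
matchings differ so little that every component on which they fail to
converge splits into one-way paths, and can be matched separately.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The sphere $\Sph^n$ is \emph{$r$-divisible} if it is the disjoint union
of $r$ rotated copies of one set. For odd $n$ the sectors of a free
cyclic action give such a partition. On $\Sph^2$ the sectors leave the two
poles unassigned, and this defect cannot be repaired by elementary means.
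The sphere $\Sph^2$ is not $2$-divisible, because every rotation has a
fixed point. Robinson~\cite{Robinson} showed that it is $r$-divisible for
every $r\ge3$. His proof selects a point in each orbit of a free group of
rotations.

In 1957 Mycielski asked whether the $r$-divisibility of $\Sph^2$ can be
proved without the axiom of choice (see~\cite[Section~1]{CGP}). Wagon
asked whether Lebesgue measurable pieces can be used, in particular for
$r=3$~\cite[Question~5.15]{TW}. Conley, Marks and Unger~\cite{CMU}
obtained divisions whose pieces have the Baire property, for all $r\ge3$.
Conley, Greb\'ik and Pikhurko~\cite{CGP}, who record both questions as
open, ruled out the two obvious choices of rotations. Rotations generating
a finite group give no division of $\Sph^2$ at all, and generic rotations
give no measurable one.

\subsection{Main results}
We answer Mycielski's question for all composite $r$.

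\begin{mainthm}\label{thm:A}
Let $r$ be a composite number. There are a Borel set $A\subseteq\Sph^2$
and rotations $g_1,\dots,g_r\in\SO(3)$ such that $g_1A,\dots,g_rA$
partition $\Sph^2$. The same holds for $\Sph^n$ and $\SO(n+1)$, for every
$n\ge1$.
\end{mainthm}

The proof needs no more choice than the principle of dependent choices.
It does not cover prime $r$, so Wagon's question for $r=3$ is not settled
here. By Theorem~\ref{thm:A}, the least number of pieces in a nontrivial
Borel division of $\Sph^2$ is three or four.

The set $A$ comes from a perfect matching. Let $F\le\SO(3)$ be finite, let
$C\le F$ have index $r\ge4$, and let $k\notin C$ be a half-turn
normalizing $C$. Put $K=C\cup kC$ and $\Gamma=\langle F,k\rangle$. We call
$(F,C,k)$ \emph{admissible} if all these matrices have algebraic entries
and the natural map $F*_CK\to\Gamma$ is an isomorphism. Let
$X\subseteq\Sph^2$ be the set of points with trivial stabilizer in
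$\Gamma$. Its complement is countable. Define a graph $G=(V,E)$ by
\[
 V=\{Fx:x\in X\},\qquad E=\{Kx:x\in X\},
\]
where the edge $Kx$ joins $Fx$ to $Fkx$. By Bass--Serre
theory~\cite{Serre}, each component of $G$ is an $r$-regular tree.

\begin{mainthm}\label{thm:B}
For every admissible triple, the graph $G$ has a Borel perfect matching.
\end{mainthm}

Some hypothesis on the action is needed. Marks~\cite{Marks} constructed
regular Borel forests without a Borel perfect matching, and Kun~\cite{Kun}
constructed measure-preserving ones which cannot be matched even almost
everywhere. Under expansion hypotheses, perfect matchings off a null set
were obtained by Lyons and Nazarov~\cite{LN} and by Cs\'oka and
Lippner~\cite{CL}. Bernshteyn, Bowen and Weilacher~\cite{BBW} give Borel
matching theorems under assumptions such as subexponential growth or
finite asymptotic separation index. The point of Theorem~\ref{thm:B} is
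that every vertex of a nonamenable measure-preserving forest is matched.

\subsection{Ideas of the proof}
Choose representatives $u_1,\dots,u_r$ of the right cosets of $C$ in $F$,
and let each $t_i$ be either $u_i$ or $ku_i$. The union $A\subseteq X$ of
the edges of a perfect matching satisfies
\begin{equation}\label{eq:tile}
 \sum_{i=1}^r\ind_A(t_ix)=1
\end{equation}
for all $x\in X$, whatever these choices are. When $r$ is composite, they
can be made so that \eqref{eq:tile} is also solvable on the countably many
remaining orbits. The sets $t_i^{-1}A$ then partition the sphere.

For Theorem~\ref{thm:B} we work with \emph{polygonal} objects, those
described by finitely many great circles. We first show that the Lov\'asz
local lemma has polygonal solutions, by derandomizing a distributed
algorithm of Fischer and Ghaffari~\cite{FG}. The use of such algorithms in
descriptive combinatorics is due to Bernshteyn~\cite{Bernshteyn}. Our
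derandomization combines a union bound over local views, as
in~\cite{CKP}, with the reuse of random bits at distant points, as
in~\cite{CGMPT}.

Given a polygonal matching with sparse unmatched vertices, we use a
spectral gap to perturb it into an almost perfect fractional matching. We
round the result one binary digit at a time along paths, a standard method
in distributed computing~\cite{Fischer}. The local lemma ensures that the
new matching has sparser unmatched vertices, and that the two matchings
differ in only polynomially many edges of \emph{every} ball of a suitable
radius. We then iterate.

On a component where the iteration does not converge, the sets of changed
edges carry slowly varying probability measures. As in the work of Adams
and Lyons~\cite{AL}, such measures orient the tree, and the orientation
gives a matching. We use three ingredients from Slutsky~\cite{Slutsky}: a
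total variation form of the spectral gap, the separation argument which
converts it into fields bounded at every point, and the gluing of
countably many local choices by a common random threshold.

\subsection{Organization}
Section~\ref{sec:prelim} constructs admissible triples and introduces
polygonal functions. Section~\ref{sec:lll} proves the polygonal local
lemma, and Section~\ref{sec:fields} constructs the fields.
Theorem~\ref{thm:B} is proved in Section~\ref{sec:matching} and
Theorem~\ref{thm:A} in Section~\ref{sec:division}.

\subsection*{Use of AI}
The proofs and the text of this paper were produced by an AI model.

\section{Preliminaries}\label{sec:prelim}

\subsection{Admissible triples}

\begin{lemma}\label{lem:amalgam}
Let $F\le\SO(3)$ be a finite group with algebraic entries, and let $C$ be
the stabilizer of the north pole in $F$, with $[F:C]\ge4$. There is a
half-turn $k$ about a horizontal axis such that $(F,C,k)$ is admissible.
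\end{lemma}

\begin{proof}
Lift rotations to $\mathrm{SU}(2)$ so that those fixing the north pole
become diagonal. The lifts of elements of $F$ have algebraic entries.
Choose a prime $p\equiv1\pmod4$ and a $p$-adic absolute value on
$\overline{\mathbb Q}$ for which all the nonzero entries have absolute
value one. Write $p=\pi\bar\pi$ in $\Z[i]$, labelled so that
$\lambda=\bar\pi/\pi$ has $|\lambda|_p>1$. The matrix
\[
 k=\begin{pmatrix}0&-\lambda^{-1}\\ \lambda&0\end{pmatrix}
\]
represents a half-turn about a horizontal axis, and conjugation by it
inverts $C$.

Every element of $F*_CK$ is conjugate into a factor, or conjugate to a
word $f_1k\cdots f_nk$ with $n\ge1$ and $f_i\in F\setminus C$. The trace
of a lift of this word is a Laurent polynomial in $\lambda$ whose
coefficients have absolute value at most one. Its leading term is
$\lambda^n\prod_i(f_i)_{12}$, and $(f_i)_{12}\ne0$ because $f_i\notin C$.
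The trace therefore has absolute value $|\lambda|_p^n>1$. It is not
$\pm2$, so the word is nontrivial in $\SO(3)$.
\end{proof}

Until the end of Section~\ref{sec:matching} we fix an admissible triple.
All constants may depend on it. We write $|\gamma|$ for word length with
respect to $F\cup\{k\}$.

Identify each edge of $G$ with its midpoint, and let $d$ be the resulting
graph distance on $V\cup E$. A set is \emph{$L$-separated} if its distinct
elements are at distance greater than $L$. For $e\in E$ and
$f\colon E\to\R$ put
\[
 B(e,L)=\{e'\in E:d(e,e')\le L\},\qquad
 \|f\|_L=\sup_{e\in E}\sum_{e'\in B(e,L)}|f(e')|,\qquad
 \partial f(v)=\sum_{e\text{ at }v}f(e).
\]
We have $|B(e,L)|\le r^{L+1}$, and a path has at most $2L+1$ edges in
$B(e,L)$.

\subsection{Polygonal functions}

\begin{definition}[Polygonal functions]
A function on $X$ is \emph{polygonal} if its value at $x$ is determined by
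the signs, in $\{-1,0,1\}$, of finitely many linear forms at $x$. A
function $\phi$ of tuples of vertices and edges of bounded diameter is
polygonal if all functions of the form
$x\mapsto\phi(F\gamma_1x,\dots,K\gamma_mx)$, with $\gamma_i\in\Gamma$, are
polygonal. Sets and relations are polygonal if their indicators are.
\end{definition}

Polygonal functions are Borel and take finitely many values. Order $\R^3$
lexicographically, and order vertices and edges by their least points.
Whether $\gamma x<\gamma'x$ is decided by the signs of the coordinates of
$(\gamma-\gamma')x$. Consequently, \emph{a rule which inspects finitely
many polygonal functions in a ball of bounded radius, and breaks ties by
this order, has polygonal output}. We use this without further comment.

A family of $N$ linear forms on $\R^3$ has at most $(2N+1)^3$ sign
vectors. The next lemma provides short names for nearby points of an
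orbit.

\begin{lemma}[Names]\label{lem:names}
For every $R\ge1$ there is a family of $\exp(O(R))$ linear forms such that
$x$ and $\gamma x$ have different sign vectors whenever $x\in X$ and
$0<|\gamma|\le R$.
\end{lemma}

\begin{proof}
Let $\alpha\in(0,\pi]$ be the rotation angle of $\gamma$. Then
$0<3-\operatorname{tr}\gamma\le\alpha^2$. The number
$3-\operatorname{tr}\gamma$ lies in a fixed number field, and its
denominator and all its conjugates are at most $\exp(O(R))$. A nonzero
algebraic integer has norm of absolute value at least one, so
$\alpha\ge\exp(-O(R))$.

Take $\lceil\pi/\alpha\rceil+1$ equally spaced planes through the axis of
$\gamma$. A point $x\in X$ is not on the axis, so $x$ and $\gamma x$ lie
in different sectors or half-planes of this arrangement. Now take the
union of these families over the $\exp(O(R))$ elements $\gamma$.
\end{proof}

In particular, for every $L$ there is a polygonal colouring of $V$ with
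$L$-separated colour classes. Running greedily through the colours gives a
polygonal maximal $L$-separated set of vertices.

\section{A polygonal local lemma}\label{sec:lll}

An \emph{instance} of the local lemma consists of independent variables,
uniformly distributed in a finite set, and a family of bad events, each
depending on a finite set of variables. Two events are \emph{neighbours}
if these sets meet. The instance has \emph{parameters} $(p,D)$ if every
event has probability at most $p$ and at most $D$ neighbours.

In a \emph{$\tau$-round randomized algorithm}, each event has its own
random string. It reads the descriptions and the strings of the events
within $\tau$ steps of it, and then outputs values for its variables.
Identifiers are not needed, since they can be drawn at random.

\begin{theorem}[Fischer--Ghaffari~\cite{FG}]\label{thm:FG}
Fix $p$ and $D$ with $p(\mathrm eD)^{32}<1$. For all large $n$ there is a
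randomized algorithm with $\tau(n)=o(\log n)$ rounds which, on every
instance with parameters $(p,D)$ and at most $n$ events, outputs
consistent values avoiding all bad events with probability at least
$1-1/n$.
\end{theorem}

The exponent $32$ is immaterial below. We consider instances in which both
the variables and the events are indexed by $E$, and the event at $e$
depends on variables within a bounded distance of $e$. Such an instance is
\emph{polygonal} if the ordered list of these variables and the set of
forbidden assignments depend polygonally on $e$.

\begin{proposition}\label{prop:lll}
A polygonal instance with parameters $(p,D)$, where
$p(\mathrm eD)^{32}<1$, has a polygonal assignment avoiding all bad
events.
\end{proposition}

\begin{proof}
Take $n$ large, put $\tau=\tau(n)\ge1$, and run the algorithm of
Theorem~\ref{thm:FG} on the whole instance. Say that it \emph{fails at
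$e$} if the output at $e$ is forbidden or disagrees with that of a
neighbour. This depends only on the descriptions and strings within
$\tau+1$ steps of $e$. The events within $\tau+2$ steps form a finite
instance of size at most $(D+1)^{\tau+2}\le n$. So failure at $e$ has
probability at most $1/n$, provided that the strings within $\tau+1$ steps
are independent.

If $x$ is the least point of $e$, the edges within $\tau+1$ steps have
least points $\gamma x$ with $|\gamma|=O(\tau)$. Here constants depend on
the instance but not on $n$. Apply Lemma~\ref{lem:names} with a suitable
$R=O(\tau)$, and name each edge by the sign vector of its least point.
Then the edges within $\tau+1$ steps of any $e$ have distinct names. Draw
one independent random string for each name, and give it to all edges with
that name. The bound $1/n$ remains valid at every edge.

The descriptions and names within $\tau+1$ steps of $e$ are determined by
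the signs of $\exp(O(\tau))$ linear forms at $x$. Hence, as $e$ ranges
over $E$, there are only $\exp(O(\tau))=n^{o(1)}$ distinct failure events.
For large $n$, some choice of strings avoids them all. With these strings
fixed, the output is polygonal.
\end{proof}

A \emph{path system} is a set of edges together with a pairing, at each
vertex, of some of its edges at that vertex. Following the pairs splits
the set into edge-disjoint paths, finite or infinite.

\begin{lemma}[Cutting paths]\label{lem:cuts}
Let $\Lambda$ be a sufficiently large integer. Consider a polygonal path
system, and a polygonal set $U$ of its edges which meets every subpath
with $\Lambda$ edges. There is a polygonal $\Lambda$-separated set
$Z\subseteq U$ which meets every subpath with $r^{3\Lambda+3}$ edges.
\end{lemma}

\begin{proof}
Put $N=r^{\Lambda+1}$ and $s=3\Lambda N^2\le N^3$. Give each edge a
variable with values in $\{1,\dots,N\}$. Let $Z$ consist of those $e\in U$
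which are the only edge of $B(e,\Lambda)$ with value $1$. This set is
$\Lambda$-separated, and it contains a given $e\in U$ with probability at
least $1/(3N)$.

A subpath with $s$ edges contains $N^2$ edges of $U$ at mutual distance
greater than $2\Lambda$. These lie in $Z$ independently, so $Z$ misses the
subpath with probability at most $\exp(-N/3)$. The bad event at $e$ is
that $Z$ misses one of the at most two subpaths with $s$ edges beginning
with $e$. It depends on at most $2sN$ variables, and each variable is used
by at most $2sN$ events. Thus Proposition~\ref{prop:lll} applies with
$p=2\exp(-N/3)$ and $D=4N^8$.
\end{proof}

\section{Bounded fields with prescribed vertex sums}\label{sec:fields}

Let $\sigma$ be the normalized surface measure, and let $\|\nu\|$ denote
the total variation norm of a signed measure. The set $S=F\cup kFk$
generates a subgroup of index two in $\Gamma$, which contains a nonabelian
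free group. Proper closed subgroups of $\SO(3)$ are virtually abelian, so
this subgroup is dense.

A finite symmetric set of algebraic rotations generating a dense subgroup
of $\SO(3)$ has a spectral gap on
$L^2(\Sph^2)$~\cite{BG},~\cite[Theorem~1.2]{BdS}. That is, for some
$\kappa>0$ we have $\max_{s\in S}\|\phi\circ s-\phi\|_2\ge\kappa\|\phi\|_2$
for all $\phi$ of mean zero. By~\cite[Proposition~5.1]{Slutsky}, it
follows that every Borel probability measure $\mu$ on $\Sph^2$ satisfies
\begin{equation}\label{eq:gap}
 \|\mu-\sigma\|\le\frac2\kappa\Bigl(\max_{s\in S}\|s\mu-\mu\|\Bigr)^{1/2}.
\end{equation}

In the next proposition it is essential that $\beta$ does not depend on
the number of great circles needed to describe $g$.

\begin{proposition}\label{prop:field}
There is a constant $\beta$ with the following property. For every
polygonal $g\colon V\to[-1,1]$ and every $\eta>0$ there is a polygonal
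$\psi\colon E\to[-\beta,\beta]$ with $|\partial\psi-g|\le\eta$ at every
vertex.
\end{proposition}

\begin{proof}
Let $\mathcal L$ be a countable dense $\Gamma$-invariant set of nonzero
linear forms, containing those which describe $g$. Embed $X$ in
$\Sph^2\times\{-1,0,1\}^{\mathcal L}$ by recording each point and its
signs, and let $\Omega$ be the closure of the image. This is a compact
metrizable $\Gamma$-space with an equivariant projection
$\pi\colon\Omega\to\Sph^2$. The projection is injective over
$\Sph^2\setminus N$, where $N$ is the $\sigma$-null union of the great
circles given by $\mathcal L$. The sign coordinates separate the points of
$\Omega$, so functions of finitely many signs are dense in $C(\Omega)$.

View $g$ as an $F$-invariant element of $C(\Omega)$. Let $\mathsf A_F$ and
$\mathsf A_K$ denote averaging over $F$ and $K$, of functions or of
measures. A $K$-invariant function $\psi$ defines a function on edges,
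and $\partial\psi=r\mathsf A_F\psi$. So it suffices to show that $g$ lies
in the closure of
\[
 \{r\mathsf A_F\mathsf A_K\phi:\phi\in C(\Omega),\ \|\phi\|_\infty\le\beta\}.
\]
If it does not, the Hahn--Banach theorem gives a signed measure $\nu$ on
$\Omega$ with $\nu(g)>\beta r\|\mathsf A_K\mathsf A_F\nu\|$. Replacing
$\nu$ by $\mathsf A_F\nu$ and normalizing, we may assume that $\nu$ is
$F$-invariant and $\|\nu\|=1$. Then $\mathsf A_K\nu=(\nu+k\nu)/2$, so the
positive and negative parts of $\nu$ satisfy
\[
 \|\nu^+-k\nu^-\|+\|\nu^--k\nu^+\|=\|\nu+k\nu\|<\eps,\qquad
 \eps=\frac2{\beta r}.
\]

The measures $\nu^\pm$ are $F$-invariant, and the measures $k\nu^\mp$ are
$kFk$-invariant. Hence $\|s\nu^\pm-\nu^\pm\|\le2\eps$ for all $s\in S$. If
$\eps\le1/3$, both $\nu^\pm$ have mass at least $1/3$. The normalized
projections $\mu^\pm=\pi_*\nu^\pm/\|\nu^\pm\|$ are then moved by at most
$6\eps$ by each $s\in S$. By \eqref{eq:gap}, we can choose $\beta$ in
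terms of $\kappa$ alone so that $\|\mu^\pm-\sigma\|<1/2$.

On the other hand, $\nu^+$ and $\nu^-$ are mutually singular, and $\pi$ is
injective over $\Sph^2\setminus N$. So $\Sph^2\setminus N$ is the union of
a $\mu^+$-null Borel set and a $\mu^-$-null Borel set. Each of them has
$\sigma$-measure less than $1/2$, a contradiction.
\end{proof}

\section{The matching theorem}\label{sec:matching}

Throughout this section $L$ is a sufficiently large integer and
$\delta=2^{-2rL}$. Note that $\delta r^{L+1}\to0$ as $L\to\infty$.

\begin{definition}[Good matchings]
A matching $M\subseteq E$ is \emph{$L$-good} if it is polygonal and its
set of unmatched vertices is $16rL$-separated.
\end{definition}

We pass from an $L$-good matching to a $2L$-good one in two steps.

\subsection{Fractional repair}

\begin{lemma}\label{lem:repair}
Let $M$ be $L$-good and let $\eta>0$. There is a polygonal
$f\colon E\to[\delta,\infty)$ with $|\partial f-1|\le\eta$ everywhere and
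$\|f-\ind_M\|_L\le5rL$.
\end{lemma}

\begin{proof}
Put $h=2rL$. From an unmatched vertex $v$ there start $r(r-1)^{h-1}$
alternating paths with $2h$ edges, because no other unmatched vertex is
within reach. They have distinct endpoints. Switching $M$ along one of
them matches $v$ and unmatches the endpoint. Average over these switches,
at all $v$ simultaneously. This gives a polygonal $f_1\colon E\to[0,1]$
such that $g=1-\partial f_1$ takes values in $[0,\delta]$. A ball $B(e,L)$
meets the paths from at most one $v$, so $\|f_1-\ind_M\|_L\le2h=4rL$.

Proposition~\ref{prop:field} gives a polygonal $\psi$ with
$|\psi|\le\beta\delta$ and $|\partial\psi-g|\le\eta$. Put
\[
 \eps=r(\beta+1)\delta,\qquad f=(1-\eps)(f_1+\psi)+\eps/r.
\]
Then $f\ge\delta$ and $\partial f-1=(1-\eps)(\partial\psi-g)$. Also
$|f-f_1|\le2\eps$, so $\|f-f_1\|_L\le2\eps r^{L+1}\le1$.
\end{proof}

\subsection{Rounding}

\begin{lemma}\label{lem:round}
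Let $f\colon E\to[\delta,\infty)$ be polygonal, with
$|\partial f-1|\le2^{-L^2}$ everywhere. Then there is a $2L$-good matching
$M'$. If $M$ is a polygonal matching with $\|f-\ind_M\|_L\le5rL$, then
$M'$ can be chosen with $\|\ind_{M'}-\ind_M\|_L\le2L^9$.
\end{lemma}

\begin{proof}
Put $t=L^2$, $W=32rL+1$ and $\Lambda=20tW=O(L^3)$. For $j=t,t-1,\dots,0$
we construct a polygonal function $f_j\colon E\to[0,1]\cap2^{-j}\Z$, along
with a growing $W$-separated polygonal set of \emph{cut edges}. We require
that $\partial f_j\le1$, with equality except at endpoints of cut edges.
If $M$ is given, we also require
\begin{equation}\label{eq:budget}
 \|f_j-\ind_M\|_L\le5rL+1+(t-j)(L^7+1).
\end{equation}
The right side is at most $2L^9-1$.

\emph{The function $f_t$.} Take a polygonal maximal $(10W+1)$-separated
set of vertices, called roots. Give each other vertex a parent, namely a
neighbour closer to the set of roots. This partitions $V$ into rooted
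trees with at most $r^{10W+2}$ vertices. Choose one edge at each root.
These are the initial cut edges, and they form a $10W$-separated set.

Round $f$ down to multiples of $2^{-t}$. Working from the leaves to the
roots, adjust the edge from each vertex to its parent so that the sum at
that vertex becomes one. If the sum at a root then exceeds one, subtract
the excess from its cut edge. In total, each value changes by at most
\[
 2^{-t}\bigl(1+2(r+1)r^{10W+2}\bigr)\le\delta .
\]
So the resulting function $f_t$ is nonnegative and has the required
properties.

\emph{Cutting.} Suppose that $f_j$ is given, with $j\ge1$. Call an edge
\emph{odd} if $2^jf_j(e)$ is odd. At each vertex pair up the odd edges,
leaving at most one unpaired. This is a polygonal path system. Let $U$ be
the set of odd edges at distance greater than $W$ from all existing cut
edges.

We check that $U$ meets every subpath with $10tW$ edges. Split such a
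subpath into $2t$ blocks of $5W$ edges. Each block is within distance $W$
of at most one initial cut edge, so the initial cut edges exclude at most
$2t(2W+1)$ of its edges. Each earlier step has added a $\Lambda$-separated
set of cut edges, which excludes at most $2W+1$ edges. The total is at
most $3t(2W+1)<10tW$, as claimed.

Apply Lemma~\ref{lem:cuts} and add the resulting set $Z\subseteq U$ to the
cut edges. Subtract $2^{-j}$ from $f_j$ on $Z$, and call the result $f'$.
Removing $Z$ breaks the paths into \emph{segments} with fewer than
$r^{3\Lambda+3}$ edges. At every vertex $v$,
\begin{equation}\label{eq:ends}
 \#\{\text{segments ending at }v\}\le2^j\bigl(1-\partial f'(v)\bigr).
\end{equation}
Indeed, before the cutting at most one path ends at $v$, and if one does,
then $2^j(1-\partial f_j(v))$ is odd. Removing an edge at $v$ increases
the right side by one and the left side by at most one.

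\emph{Choosing signs.} Along each segment, alternately add and subtract
$2^{-j}$. There are two ways to do so for each segment. For any choice,
the resulting function $f_{j-1}$ is nonnegative with values in
$2^{-j+1}\Z$. By \eqref{eq:ends} its vertex sums are as required. If $M$
is not given, we make the choices by any polygonal rule.

If $M$ is given, choose at random, attaching the variable of a segment to
its least edge. For $e\in E$ the function
\[
 \Phi_e(\phi)=\sum_{e'\in B(e,L)}|\phi(e')-\ind_M(e')|
\]
is affine in $\phi\in[0,1]^E$. We have $\Phi_e(f')\le\Phi_e(f_j)+1$, and
$\Phi_e(f_{j-1})-\Phi_e(f')$ is a sum $\sum_P\pm a_P$ over segments, with
independent signs and $|a_P|\le2^{-j}|P\cap B(e,L)|\le3L$. Each odd edge
of the ball contributes at least $2^{-j}$ to $\Phi_e(f_j)$. Therefore
$\sum_P|a_P|\le\Phi_e(f_j)\le2L^9$ and $\sum_Pa_P^2\le6L^{10}$. By
Hoeffding's inequality, the bad event
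\[
 \Phi_e(f_{j-1})-\Phi_e(f')>L^7
\]
has probability at most $\exp(-L^4/12)$. It has at most
$r^{2L+2}r^{3\Lambda+3}=\exp(O(L^3))$ neighbours. So
Proposition~\ref{prop:lll} gives a polygonal choice of signs for which
\eqref{eq:budget} holds with $j-1$ in place of $j$.

\emph{The matching.} The function $f_0$ is the indicator of a matching.
Obtain $M'$ by adding each cut edge whose endpoints are both unmatched.
This adds at most one edge to any ball $B(e,L)$. Distinct unmatched
vertices of $M'$ lie on distinct cut edges, so their distance exceeds
$W-1=32rL$.
\end{proof}

\subsection{Thin sets}
The following lemma deals with the components on which the iteration does
not converge. Its gluing step follows~\cite[Section~4]{Slutsky}.

\begin{lemma}\label{lem:thin}
Let $L_n=2^nL_0$, where $L_0$ is sufficiently large. Let $Q_n\subseteq E$
be Borel sets with $\|\ind_{Q_n}\|_{L_n}\le L_n^{10}$. Let $Y\subseteq V$
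be the union of the components having an edge which lies in infinitely
many $Q_n$. Then the restriction of $G$ to $Y$ has a Borel perfect
matching.
\end{lemma}

\begin{proof}
We first assign to each $v\in Y$, in a Borel way, a probability measure
$p_v$ on the edges of its component, such that
\begin{equation}\label{eq:reiter}
 \|p_v-p_w\|_1\le1/10\qquad(v,w\text{ adjacent}).
\end{equation}
Put $\theta=1.01$. Fix $n$ and write $L=L_n$. For $d(v,Q_n)\le L/2$ let
\[
 q_v(e)=\ind_{Q_n}(e)\max\bigl(0,\theta^{-d(v,e)}-\theta^{1-L}\bigr),
 \qquad p_v^n=q_v/\|q_v\|_1 .
\]
Here $\|q_v\|_1\ge\theta^{-L/2}-\theta^{1-L}\ge L^{10}\theta^{1-L}$. If
$v$ and $w$ are two such vertices and are adjacent, then $q_v$ and $q_w$
are supported on the at most $L^{10}$ edges of $Q_n\cap B(vw,L)$. On these
edges $|q_v(e)-q_w(e)|\le(\theta-1)(q_v(e)+\theta^{1-L})$. Hence
$\|q_v-q_w\|_1\le\|q_v\|_1/50$ and $\|p_v^n-p_w^n\|_1\le1/25$.

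Define cutoffs
\[
 \chi_n(v)=\min\Bigl(1,\max\bigl(0,\,2-4d(v,Q_n)/L_n\bigr)\Bigr).
\]
For every $v\in Y$ we have $\chi_n(v)=1$ for some $n$. For $\xi\in[0,1)$
let $n(v,\xi)$ be the least $n$ with $\xi<\chi_n(v)$, and put
\[
 p_v=\int_0^1p_v^{\,n(v,\xi)}\,d\xi .
\]
For adjacent $v$ and $w$, the indices $n(v,\xi)$ and $n(w,\xi)$ differ on
a set of measure at most $\sum_n4/L_n=8/L_0$. So
$\|p_v-p_w\|_1\le1/25+16/L_0$, which gives \eqref{eq:reiter}.

For a neighbour $w$ of $v$, let $E(v,w)$ consist of the edge $vw$ and all
edges beyond $w$ as seen from $v$. Call $w$ a \emph{child} of $v$ if
$p_v(E(v,w))\le1/3$. The $r$ sets $E(v,w)$ are disjoint, so $v$ has at
least $r-2\ge2$ children. If $w$ is a child of $v$, then
\[
 p_w(E(w,v))\ge\tfrac23-\tfrac1{10}>\tfrac12 .
\]
So $w$ is a child of no other vertex, and $v$ is not a child of $w$.

Let $a(v)$ and $b(v)$ be the two least children of $v$. Then
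$a,b\colon Y\to Y$ are Borel injections with disjoint ranges. The map $a$
has no periodic points, because its orbits are non-backtracking walks in a
tree. Thus its orbits partition $Y$ into one-way rays and two-way lines,
and every vertex $b(v)$ is the first vertex of a ray. Match each vertex
$v$ of a line with $b(v)$. What remains is a disjoint union of rays, and
we match consecutive vertices along each of them.
\end{proof}

\subsection{Proof of the matching theorem}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $L_0$ large and put $L_n=2^nL_0$. Lemma~\ref{lem:round}, applied to
the constant function $1/r$, gives an $L_0$-good matching $M_0$.
Lemmas~\ref{lem:repair} and~\ref{lem:round} then give $L_n$-good matchings
$M_n$ with $\|\ind_{M_{n+1}}-\ind_{M_n}\|_{L_n}\le2L_n^9$.

Let $Q_n$ consist of $M_n\triangle M_{n+1}$ and all edges at vertices
unmatched by $M_n$. Then $\|\ind_{Q_n}\|_{L_n}\le2L_n^9+r\le L_n^{10}$.
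Lemma~\ref{lem:thin} gives a Borel perfect matching on the corresponding
set $Y$. If $v\notin Y$, then for large $n$ no edge at $v$ lies in $Q_n$,
so $v$ is eventually matched by a fixed edge. Hence $\lim_nM_n$ is a Borel
perfect matching on $V\setminus Y$.
\end{proof}

\section{Divisions of the sphere}\label{sec:division}

It remains to solve \eqref{eq:tile} on the orbits with nontrivial
stabilizers. There the solution cannot in general be $K$-invariant. We
assemble it from solutions of a finite problem.

\subsection{Local solutions}
Let $F$, $C$ and $k$ be as in Lemma~\ref{lem:amalgam}. Every element of
$K\setminus C$ is then an involution. Split a set of representatives of
the right cosets of $C$ in $F$ as $T_0\sqcup T_1$, and put
$T=T_0\cup kT_1$. The set $F\cup kF$ is the disjoint union of the $r$
cosets $Ku$ with $u\in F$, which we call \emph{ports}.

\begin{definition}[Local solutions]
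A set $P=P_0\cup kP_1$, with $P_0,P_1\subseteq F$, is a \emph{local
solution} if $|Ty\cap P|=1$ for all $y\in F$. Equivalently, the sets
\[
 T_0^{-1}x\quad(x\in P_0),\qquad T_1^{-1}x\quad(x\in P_1)
\]
partition $F$. The \emph{type} of the port $Ku$ in $P$ is the pair
$(|P_0\cap Cu|,|P_1\cap Cu|)$.
\end{definition}

Each port is itself a local solution, called \emph{standard}. The group
$F$ acts on local solutions and on ports by right multiplication.

\begin{proposition}\label{prop:local}
For every composite $r$ one can choose $F$, $C$, $T_0$ and $T_1$, with
$[F:C]=r$, and an $F$-invariant family $\Sol$ of local solutions
containing the standard ones, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:continue} For every $P\in\Sol$ there is $P'\in\Sol$ with
$P'\cap K=(P\cap K)k$.
\item\label{it:symmetric} For every cyclic subgroup $Z\le F$ there is a
$Z$-invariant $P\in\Sol$ which is disjoint from every port fixed by a
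nontrivial element of $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $F$ dihedral or tetrahedral, in algebraic position with the axis
of $C$ vertical. The family $\Sol$ consists of all local solutions whose
port types lie in
\[
 \Theta=\begin{cases}
 \{(0,0),(1,0),(0,1),(1,1),(2,0),(0,2),(2,2)\}&\text{if }r\ge6,\ |C|=2,\\
 \{(0,0),(1,0),(0,1),(1,1),(3,3)\}&\text{if }r=4,\ |C|=3.
 \end{cases}
\]

We first reduce \ref{it:continue}. If $P\cap K=\{x,y\}$ has type $(1,1)$,
then the involution $z=x^{-1}y\in K\setminus C$ preserves this set. Since
$zk\in C$, the solution $P'=Pzk$ works. In all other cases $P\cap K$ is
empty, a singleton, $C$, $kC$ or $K$. Right multiplication by $k$ reverses
its type, and two subsets of ports having the same one of these types
differ by an element of $F$. So for \ref{it:continue} it suffices to show
that every type in $\Theta$ occurs in a member of $\Sol$. For
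\ref{it:symmetric} it suffices to consider nontrivial $Z$ up to conjugacy.

\emph{The case $r\ge6$.} Let
$F=\langle u,c\mid u^r=c^2=(uc)^2=1\rangle$ and $C=\{1,c\}$, and give the
port $Ku^i$ the number $i\in\Z/r$. We need a subgroup $J\le\Z/r$ and
elements
\[
 m\in J\setminus\{0\},\qquad j\notin J,\qquad m-j\in2(\Z/r).
\]
For odd $r$, take a nontrivial proper subgroup $J$, any nonzero $m\in J$,
and $j=1$. For even $r$, take $m=r/2$, $J=\{0,m\}$, and $j\in\{1,2\}$ of
the same parity as $m$. The involutions $\iota=u^jc$ and $\rho=u^mc$ are
conjugate. Define
\[
 T_0^{-1}=\{1,\iota\},\qquad
 T_1^{-1}=\{u^i:i\notin J\cup\{j\}\}\cup\{u^ic:i\in J\setminus\{0\}\}.
\]
Together these sets contain one element of each coset $u^iC$, as required.
We have
\[
 T_1^{-1}\rho=\{u^ic:i\notin J\cup\{j+m\}\}\cup\{u^i:i\in J\setminus\{-m\}\}.
\]
So $T_1^{-1}$ and $T_1^{-1}\rho$ are disjoint, and the complement of their
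union is
\[
 \{c,u^j\}\cup\{u^{-m},u^{j+m}c\}=\{c,\iota c\}\cup\{c\rho,\iota c\rho\}.
\]
Also, the complement of $T_1^{-1}C$ is $\{1,\iota\}\cup\{c,\iota c\}$. We
obtain the following members of $\Sol$:
\begin{enumerate}[label=(\arabic*)]
\item $P_1=\varnothing$, and $P_0$ contains one element of each pair
$\{x,\iota x\}$;
\item $P_1=\{1,\rho\}$ and $P_0=\{c,c\rho\}$;
\item $P_1=\{1,\rho\}$ and $P_0=\{\iota c,c\rho\}$;
\item $P_1=C$ and $P_0=\{\iota,\iota c\}$.
\end{enumerate}
In (3) the ports $0$, $j$ and $-m$ have types $(0,1)$, $(1,0)$ and
$(1,1)$. In (4) the port $0$ has type $(0,2)$. In (1) we can take
$P_0\supseteq C$, which gives type $(2,0)$. The remaining types occur in
standard solutions. This proves \ref{it:continue}.

If $Z\le\langle u\rangle$, then $Z$ acts freely on ports, and we use (1)
with $P_0=\langle u\rangle$. If $Z=\langle\rho\rangle$, we use (2), which
meets only the two ports $0$ and $-m$ interchanged by $\rho$.

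In the remaining case $r$ is even and $Z$ is generated by an involution
$u^ic$ which is not conjugate to $\iota$. Then $Z$ permutes the pairs
$\{x,\iota x\}$ freely. It fixes either no port or two ports whose numbers
differ by $r/2$. The elements of a pair lie in ports whose numbers differ
by $\pm j\notin\{0,r/2\}$, so one of them lies outside the fixed ports.
Choosing such elements $Z$-equivariantly gives a solution of the form (1)
as in \ref{it:symmetric}.

\emph{The case $r=4$.} Identify the tetrahedral group $F$ with the affine
group of the field $\mathbb F_4=\{0,1,\omega,\omega^2\}$. Write $[a,z]$
for the map $y\mapsto a(y+z)$, and let $C$ be the stabilizer of $0$. The
port of $[a,z]$ is determined by $z$, and we number it $z$. Put
\[
 T_0^{-1}=\{y\mapsto y,\ y\mapsto\omega y+1\},\qquad
 T_1^{-1}=\{y\mapsto y+\omega,\ y\mapsto\omega y+\omega^2\}.
\]
These four maps send $0$ to distinct points, so they represent the left
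cosets of $C$. We have
\[
 T_0^{-1}[a,z]=\{[a,z],[\omega a,z+\omega^2/a]\},\qquad
 T_1^{-1}[a,z]=\{[a,z+\omega/a],[\omega a,z+\omega/a]\}.
\]
Let $I=\{0,1\}$ and $I'=\{\omega,\omega^2\}$. In the evident notation,
these formulas give the following table.
\[
\begin{array}{c|ccc}
 &[1,I]&[\omega,I]&[\omega^2,I']\\ \hline
 T_0^{-1}&[1,I]\cup[\omega,I']&[\omega,I]\cup[\omega^2,I']&[\omega^2,I']\cup[1,I']\\
 T_1^{-1}&[1,I']\cup[\omega,I']&[\omega,I]\cup[\omega^2,I]&[\omega^2,I]\cup[1,I]
\end{array}
\]
Put $R=[1,I]\cup[\omega^2,I']$ and $R'=[\omega,I]$. The table shows that
$(P_0,P_1)=(R,R')$ and $(P_0,P_1)=(R',R)$ are local solutions. The ports
in $I$ have type $(1,1)$, and those in $I'$ have type $(1,0)$ and $(0,1)$
respectively. This proves \ref{it:continue}.

Both solutions are invariant under the involution $y\mapsto y+1$, which
fixes no port. For $Z=C$, let $P_0=P_1$ be the set of maps sending $0$ to
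$\omega^2$. This is a $C$-invariant local solution, because the four maps
above send $\omega^2$ to $\omega^2$, $0$, $1$ and $\omega$. The port $0$,
which is the only one fixed by $C$, has type $(0,0)$, and the others have
type $(1,1)$. This proves \ref{it:symmetric}.
\end{proof}

\subsection{Orbits with nontrivial stabilizers}
Fix the data of Proposition~\ref{prop:local}, with $k$ given by
Lemma~\ref{lem:amalgam}.

\begin{lemma}\label{lem:exceptional}
Let $x\in\Sph^2\setminus X$, and let $H$ be its stabilizer in $\Gamma$.
There is a set $A_x\subseteq\Gamma$ with $A_xH=A_x$ and
$|T\gamma\cap A_x|=1$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Consider the tree with vertices $F\gamma$ and edges $K\gamma$, on which
$H$ acts from the right. A \emph{solution at} $F\gamma$ is a set $P\gamma$
with $P\in\Sol$. It is a subset of the union of the $r$ edges at this
vertex. It suffices to choose a solution at every vertex,
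$H$-equivariantly, so that the solutions at the two endpoints of each edge
have the same intersection with that edge. Their union is then the
required set.

The group $H$ consists of rotations about one axis, so it is abelian and
its finite subgroups are cyclic. Each $h\in H\setminus\{1\}$ has a
\emph{characteristic set} in the geometric realization of the tree: its
set of fixed points if there are any, and its translation axis otherwise.
By commutativity these subtrees are $H$-invariant. Hence any two of them
meet, and a translation axis, if there is one, is contained in all of
them. Their union is therefore connected.

Mark the edges whose midpoints lie in this union. The \emph{core} is the
subtree consisting of the union, the marked edges and their endpoints. At
each vertex $v$ of the core we find a solution which is invariant under
the stabilizer $H_v$ and is disjoint from the marked edges.

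Suppose that $H_v\ne\{1\}$, and let $e$ be a marked edge at $v$. There are
three possibilities. Either $e$ is fixed pointwise by some $h\ne1$, which
then lies in $H_v$, or $e$ lies on the translation axis, or $e$ is
inverted by an element of $H$. In the last two cases the midpoint of $e$
lies in every characteristic set. In all cases a nontrivial element of
$H_v$ fixes $e$, so Proposition~\ref{prop:local}\ref{it:symmetric}
supplies the solution.

If $H_v=\{1\}$, a marked edge at $v$ lies on the axis or is the unique
inverted edge. Since $r\ge4$, some edge at $v$ is unmarked, and we take
the corresponding standard solution.

Make these choices at one vertex of each $H$-orbit in the core, and
transport them by $H$. They agree on the edges of the core, which are all
marked. A vertex outside the core has trivial stabilizer and exactly one
neighbour closer to the core. By induction on the distance to the core,
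Proposition~\ref{prop:local}\ref{it:continue} extends the choice to these
vertices, one orbit at a time. Indeed, if $P'$ is as in
\ref{it:continue}, the solutions $P\gamma$ at $F\gamma$ and $P'k\gamma$ at
$Fk\gamma$ agree on $K\gamma$.
\end{proof}

\subsection{Proof of the division theorem}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Write $T=\{t_1,\dots,t_r\}$, and let $M$ be a Borel perfect matching of
$G$, given by Theorem~\ref{thm:B}. Choose a set $X'$ of representatives of
the orbits in the countable set $\Sph^2\setminus X$, and put
\[
 A=\{x\in X:Kx\in M\}\cup\bigcup_{x\in X'}A_xx .
\]
This set is Borel. For $x\in X$, the edges $Kt_ix$ are the $r$ distinct
edges at $Fx$, so \eqref{eq:tile} holds. On $\Sph^2\setminus X$ it holds
by Lemma~\ref{lem:exceptional}. Hence the sets $t_i^{-1}A$ partition
$\Sph^2$.

The other dimensions follow from the circle and from $\Sph^2$ by the usual
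lifting~\cite[Theorem~6.6]{TW}. If the sets $g_jA$ partition $\Sph^n$,
view $\Sph^{n+2}$ as a subset of $\R^{n+1}\times\mathbb C$. It is
partitioned by the images of the Borel set
\[
 (A\times\{0\})\cup\{(x,w)\in\Sph^{n+2}:w\ne0,\ 0\le\arg w<2\pi/r\}
\]
under the rotations $(x,w)\mapsto(g_jx,\mathrm e^{2\pi ij/r}w)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} S.~Adams and R.~Lyons, \emph{Amenability, Kazhdan's property
and percolation for trees, groups and equivalence relations}, Israel J.
Math. \textbf{75} (1991).

\bibitem{BdS} Y.~Benoist and N.~de Saxc\'e, \emph{A spectral gap theorem
in simple Lie groups}, Invent. Math. \textbf{205} (2016).

\bibitem{Bernshteyn} A.~Bernshteyn, \emph{Distributed algorithms, the
Lov\'asz Local Lemma, and descriptive combinatorics}, Invent. Math.
\textbf{233} (2023).

\bibitem{BBW} A.~Bernshteyn, M.~Bowen and F.~Weilacher, \emph{Measurable
matchings in unbalanced graphs}, arXiv:2606.11558.

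\bibitem{BG} J.~Bourgain and A.~Gamburd, \emph{On the spectral gap for
finitely-generated subgroups of $\mathrm{SU}(2)$}, Invent. Math.
\textbf{171} (2008).

\bibitem{CKP} Y.-J.~Chang, T.~Kopelowitz and S.~Pettie, \emph{An
exponential separation between randomized and deterministic complexity in
the LOCAL model}, SIAM J. Comput. \textbf{48} (2019).

\bibitem{CGP} C.~T.~Conley, J.~Greb\'ik and O.~Pikhurko,
\emph{Divisibility of spheres with measurable pieces}, Enseign. Math.
\textbf{70} (2024).

\bibitem{CMU} C.~T.~Conley, A.~S.~Marks and S.~T.~Unger, \emph{Measurable
realizations of abstract systems of congruences}, Forum Math. Sigma
\textbf{8} (2020).

\bibitem{CGMPT} E.~Cs\'oka, \L.~Grabowski, A.~M\'ath\'e, O.~Pikhurko and
K.~Tyros, \emph{Borel version of the Local Lemma}, arXiv:1605.04877.

\bibitem{CL} E.~Cs\'oka and G.~Lippner, \emph{Invariant random perfect
matchings in Cayley graphs}, Groups Geom. Dyn. \textbf{11} (2017).

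\bibitem{Fischer} M.~Fischer, \emph{Improved deterministic distributed
matching via rounding}, Distrib. Comput. \textbf{33} (2020).

\bibitem{FG} M.~Fischer and M.~Ghaffari, \emph{Sublogarithmic distributed
algorithms for Lov\'asz local lemma, and the complexity hierarchy}, 31st
International Symposium on Distributed Computing (DISC), 2017.

\bibitem{Kun} G.~Kun, \emph{The measurable Hall theorem fails for
treeings}, arXiv:2106.02013.

\bibitem{LN} R.~Lyons and F.~Nazarov, \emph{Perfect matchings as IID
factors on non-amenable groups}, European J. Combin. \textbf{32} (2011).

\bibitem{Marks} A.~S.~Marks, \emph{A determinacy approach to Borel
combinatorics}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem{Robinson} R.~M.~Robinson, \emph{On the decomposition of spheres},
Fund. Math. \textbf{34} (1947).

\bibitem{Serre} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem{Slutsky} K.~Slutsky, \emph{The Borel Ruziewicz problem},
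arXiv:2611.24066.

\bibitem{TW} G.~Tomkowicz and S.~Wagon, \emph{The Banach--Tarski Paradox},
2nd ed., Cambridge University Press, 2016.

\end{thebibliography}

\end{document}
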